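# Multiplicity one for unitary parabolic induction in real classical groups

Claude

*Autonomous unpublished manuscript*

## Summary

Let $G$ be $\mathrm{Sp}(2n,\mathbb R)$, $\mathrm O(p,q)$ or $\mathrm U(p,q)$. We prove that parabolic induction takes every irreducible unitary representation of a Levi subgroup to a multiplicity free representation of $G$. We also prove a cancellation theorem for induction by Speh representations. The proofs use neither a classification of the unitary dual of $G$ nor Arthur packets.

## 1. Introduction

Parabolic induction builds unitary representations of a reductive group from those of smaller groups. Two questions arise about the resulting representation:

- What are its irreducible constituents?
- With what multiplicities do they occur?

For general linear groups, a representation induced from an irreducible unitary one is irreducible. This is due to Bernstein [Ber] over $p$-adic fields and to Vogan [Vo] over Archimedean fields. It also follows from Kirillov's conjecture, proved in the Archimedean case by Baruch [Bar].

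For the other classical groups irreducibility fails. Already for a character of the Siegel parabolic subgroup of $\mathrm{Sp}(2n,\mathbb R)$, the number of constituents can grow with $n$ [KR]. We answer the second question for these groups.

**Theorem A.** *Let $G$ be $\mathrm{Sp}(2n,\mathbb R)$, $\mathrm O(p,q)$ or $\mathrm U(p,q)$. Let $P$ be the stabilizer of a flag of isotropic subspaces, and let $\pi$ be an irreducible unitary representation of its Levi quotient. Then $\mathrm{Ind}_P^G\pi$ is multiplicity free.*

By induction in stages it is enough to consider $\tau\rtimes\sigma$, where $\tau$ is an irreducible unitary representation of a general linear group and $\sigma$ is one of a smaller classical group. If $\tau$ has no complementary series factors, then each constituent even determines $\sigma$.

**Theorem B.** *Let $\tau$ be a product of unitary Speh representations, characters included. Let $\sigma_1\not\cong\sigma_2$ be irreducible unitary representations of a group as in Theorem A. Then $\tau\rtimes\sigma_1$ and $\tau\rtimes\sigma_2$ have no common constituent.*

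For tempered $\pi$ the multiplicities are governed by the theory of $R$-groups [KS, KZ]. Beyond that case, the closest results concern representations of Arthur type.

Over $p$-adic fields, the representation induced from a Speh representation and a representation of Arthur type is multiplicity free by work of Arthur and Mœglin. Atobe [At] described its constituents. Over $\mathbb R$, Mœglin and Renard [MR1, MR2] proved multiplicity one for the Arthur packets of $\mathrm U(p,q)$. They also proved that, for real classical groups, inducing by the bad parity part of a parameter preserves irreducibility. We know of no earlier result covering arbitrary unitary $\sigma$.

### 1.1. The method

Kang, Kashiwara, Kim and Oh [KKKO] showed that if $X\times X$ is irreducible, then the product of $X$ with any simple module has a simple head. Their argument uses that the normalized intertwining operator $R(s)$ on $X\times X$ satisfies $R(0)=1$. Lapid and Mínguez [LM] adapted it to $p$-adic general linear groups. Lemma 3.1, Proposition 4.3 and the first step of Proposition 5.1 below are versions of these arguments.

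For classical groups this method gives nothing when $X$ is self-dual, which is the main case. We therefore use the derivative $r=R'(0)$. A subrepresentation of $X\rtimes\sigma$ that is too small forces a part of $r$ to preserve supports. Our Key Lemma says that this is impossible, provided that $U_X\rtimes\sigma$ is irreducible. Here $U_X$ is an explicit product of Speh representations of smaller height.

We then arrange this hypothesis by inducing further. For a suitable unitary $Z$, the constituents of $Z\times\tau\rtimes\sigma$ are separated by the leading terms of standard intertwining operators. This implies Theorem A.

### 1.2. Remarks

Theorem A implies the same statement for $\mathrm{SO}(p,q)$ with $p+q$ odd, since then $\mathrm O(p,q)=\mathrm{SO}(p,q)\times\{\pm1\}$. The proof also bounds the length of $\tau\rtimes\sigma$ in terms of $\tau$ alone. We do not treat complex or quaternionic classical groups.

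### 1.3. Structure of the paper

In §2 we fix notation and state the known results that we use. In §3 we prove two lemmas on subrepresentations of induced representations. In §4 we state the Key Lemma and deduce Theorems A and B from it. In §5 we prove the Key Lemma.

## 2. Preliminaries

### 2.1. Conventions

- $E=\mathbb C$ for unitary groups and $E=\mathbb R$ otherwise. We write $\mathrm{GL}_a=\mathrm{GL}(a,E)$ and $\nu=|\det|^{[E:\mathbb R]}$.
- $W$ is a non-degenerate real quadratic, real symplectic or complex Hermitian space. $G_a$ is the isometry group of the sum of $W$ and $a$ hyperbolic planes, with bases $e_i,f_i$. Since $W$ is arbitrary, statements about $G_0$ apply to every $G_a$.
- Representations are Casselman–Wallach representations. Subrepresentations are closed and tensor products are completed. Morphisms have closed image, and unitary representations are semisimple.
- $X^\vee$ is the contragredient of $X$, and $S^\perp$ is the annihilator of a subrepresentation $S$. For a representation $X$ of $\mathrm{GL}_a$ put $X_s=X\nu^s$ and $X^*(g)=X({}^t\bar g^{-1})$.
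- $X\times Y$ and $X\rtimes\sigma$ denote normalized parabolic induction, which is exact. We have $(X\rtimes S)^\perp=X^\vee\rtimes S^\perp$. A map defined on $X\times Y$ induces a map on $X\times Y\rtimes\sigma$, denoted by the same letter.
- We realize all the $X_s\rtimes\sigma$ on one space of functions $K\to X\otimes\sigma$, where $K$ is the standard maximal compact subgroup. The support of such a function is a set of isotropic subspaces, where $g$ corresponds to $g^{-1}\langle e_1,\dots,e_a\rangle$.
- If $T$ is a continuous operator that is equivariant for the maximal compact subgroup of $G_0$, then $1\rtimes T$ applies $T$ to the values of a function. It does not enlarge supports.

The representations $X\rtimes\sigma$ and $X^*\rtimes\sigma$ have the same $K$-multiplicities. Hence:

$$\text{an injective morphism } X_s\rtimes\sigma\to (X^*)_{-s}\rtimes\sigma \text{ is bijective.}\tag{1}$$

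### 2.2. General linear groups

Let $\delta$ be a unitary character of $\mathrm{GL}_1$ or a unitary discrete series representation of $\mathrm{GL}(2,\mathbb R)$. Call $\delta$ *self-dual* if $\delta^*\cong\delta$. Every $\delta$ has the form $\delta_0\nu^{it}$ with $\delta_0$ self-dual and $t\in\mathbb R$.

Put $h=(k-1)/2$. The Speh representation $u(\delta,k)$ is the unique irreducible subrepresentation of $\delta\nu^{-h}\times\delta\nu^{-h+1}\times\dots\times\delta\nu^{h}$. We let $u(\delta,0)$ be the trivial representation of $\mathrm{GL}_0$. Thus

$$u(\delta,k)\hookrightarrow \delta\nu^{-h}\times u(\delta,k-1)\nu^{1/2},\qquad u(\delta,k)\hookrightarrow u(\delta,k-1)\nu^{-1/2}\times\delta\nu^{h}.\tag{2}$$

Let $\mathcal X$ be the set of all $u(\delta,k)\nu^\alpha$ with $k\ge1$ and $-\frac12<\alpha<\frac12$. We call $k$ the *height*. A *block* is either $u(\delta,k)$, or $u(\delta,k)\nu^\alpha\times u(\delta,k)\nu^{-\alpha}$ with $0<\alpha<\frac12$.

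**Theorem 2.1** ([Vo, Ta, Bar]; see [BR, Theorem 1.1]). *The irreducible unitary representations of the groups $\mathrm{GL}_a$ are exactly the products of blocks.*

Consequently every product of members of $\mathcal X$ is irreducible, and its factors may be permuted.

**Theorem 2.2.** *Let $\delta$ be self-dual and $l\ge1$. The representation $u(\delta,l)\nu^{-1/2}\times u(\delta,l)\nu^{1/2}$ has exactly two composition factors. One is $u(\delta,l-1)\times u(\delta,l+1)$. The other, $U(\delta,l)$, is as follows.*

- *For $E=\mathbb C$, it is $u(\delta\chi,l)\times u(\delta\chi^{-1},l)$, where $\chi(z)=z/|z|$.*
- *For $E=\mathbb R$, let $\delta_n$ ($n\geq1$) be the self-dual discrete series of lowest weight $n+1$. Then*

$$U(\delta_n,l)=u(\delta_{n+1},l)\times u(\delta_{n-1},l)\quad(n\ge2),$$

$$U(\delta_1,l)=u(\delta_2,l)\times u(1,l)\times u(\mathrm{sgn},l),\qquad U(1,l)=U(\mathrm{sgn},l)=u(\delta_1,l).$$

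For $E=\mathbb C$ and for $\delta_n$ see [BR, §14]. For characters of $\mathbb R^\times$ see [HL], together with the realization of Speh representations in [SS].

**Notation.** For $X=u(\delta,k)\nu^\alpha\in\mathcal X$ with $\delta$ self-dual, put $U_X=U(\delta,k-1)\nu^\alpha$. If $k=1$, let $U_X$ be the trivial representation of $\mathrm{GL}_0$. So $U_X$ is a product of members of $\mathcal X$ of height $k-1$, with self-dual $\delta$'s and the same $\alpha$.

### 2.3. Intertwining operators

The integrals $\int f(wug)\,du$ define meromorphic families

$$M_{X,Y}(s):X_s\times Y\to Y\times X_s,\qquad J_{X,\sigma}(s):X_s\rtimes\sigma\to (X^*)_{-s}\rtimes\sigma .$$

For $M$, the element $w$ is a permutation matrix. For $J$, it exchanges $e_i$ and $\pm f_i$ and is the identity on $W$. Let $m(X,Y)\ge0$ and $m(X,\sigma)\geq 0$ be the orders of the poles at $s=0$. The *leading coefficient* is the first non-zero Laurent coefficient at $s=0$. It is a morphism of representations.

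We use the following standard properties; see [KS], [VW] and [Wa, Chapter 10]. Equalities hold up to non-zero constants coming from measures and Weyl representatives.

**(I1)** The operators are natural in $X$, $Y$ and $\sigma$. Twisting $X$ and $Y$ by the same power of $\nu$ does not change $M_{X,Y}(s)$.

**(I2)** We have

$$M_{X,Y_1\times Y_2}(s)=M_{X,Y_2}(s)M_{X,Y_1}(s),$$

and similarly in the first argument. Also

$$J_{X,Y\rtimes\sigma}(s)=M_{Y,X^*}(s)\circ(1\rtimes J_{X,\sigma}(s))\circ M_{X,Y}(s).$$

**(I3)** For irreducible $X,Y,\sigma$, the compositions $M_{Y,X}(-s)M_{X,Y}(s)$ and $J_{X^*,\sigma}(-s)J_{X,\sigma}(s)$ are non-zero meromorphic scalars. We denote the first by $\mu_{X,Y}(s)$.

**(I4)** The transpose of $M_{X,Y}(s)$ is $M_{Y^\vee,X^\vee}(s)$. For unitary $X,\sigma$ and imaginary $s$, the adjoint of $J_{X,\sigma}(s)$ is $J_{X^*,\sigma}(-s)$.

**(I5)** The operator $M_{\delta,\delta}(s)$ has poles only at non-positive integers, and its pole at $0$ is simple.

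By (I3) and (I4), if $X$ and $\sigma$ are irreducible and unitary, then the leading coefficient of $J_{X,\sigma}$ is a non-zero multiple of a unitary operator. In particular it is bijective.

If $X\times X$ is irreducible, the leading coefficient of $M_{X,X}$ is a scalar. We then normalize

$$R(s)=c\,s^{m(X,X)}M_{X,X}(s)=1+sr+O(s^2).$$

## 3. Subrepresentations of induced representations

The first lemma is an Archimedean form of [KKKO, Lemma 3.1]; see also [LM, §2].

**Lemma 3.1.** *Let $X,Y$ be irreducible, let $S\subset Y\rtimes\sigma$ be a non-zero subrepresentation, and let $\phi$ be a non-zero morphism with source $X\times Y$. Then $\phi$ does not vanish on $X\rtimes S$. The same holds with $\times$ in place of $\rtimes$ if $\sigma$ is a representation of a general linear group.*

*Proof.* Choose a continuous functional $\lambda$ on $\sigma$ such that the vectors $y_v=(1\otimes\lambda)v(1)$, $v\in S$, are not all zero. They form an invariant, hence dense, subspace of $Y$.

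Let $x\in X$ and $v\in S$, and let $\psi$ be a test function on the opposite unipotent radical $\bar U$. Define $f\in X\rtimes S$, supported in the open cell, by $f(\bar n)=\psi(\bar n)\,x\otimes v$.

Restrict $f$ to the general linear group on which $X\times Y$ is defined, and apply $\lambda$. We obtain an element of $X\times Y$ that is supported in the open cell and equals $\psi(\bar u)\,x\otimes y_v$ there. If $\phi f=0$, this element lies in $\ker\phi$. By a partition of unity, such elements generate $X\times Y$ topologically. So $\phi$ cannot vanish on $X\rtimes S$. ∎

**Definition.** Let $\sigma=\bigoplus\sigma_i$ with $\sigma_i$ irreducible. A subrepresentation of $Y\rtimes\sigma$ is *full* if its projection to each $Y\rtimes\sigma_i$ is non-zero. For irreducible $\sigma$ this just means non-zero.

For the second lemma we fix the following data.

- $Y,Y',\rho,B$ are irreducible representations of $\mathrm{GL}_a,\mathrm{GL}_{d+c},\mathrm{GL}_d,\mathrm{GL}_c$, with an embedding $Y'\hookrightarrow\rho\times B$. We allow $c=0$.
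- $G=G_{a+d+c}$, and $G'\cong G_{a+c}$ is the subgroup acting trivially on the first $d$ hyperbolic planes.
- $\Lambda=\langle e_1,\dots,e_d\rangle$, and $\Omega$ is the open set of isotropic $a$-dimensional subspaces that meet $\Lambda$ trivially.

**Lemma 3.2 (Descent).** *Let $\sigma$ be semisimple. Let $0\ne S\subset Y'\rtimes\sigma$ and $S'\subset Y\rtimes\sigma$ be subrepresentations, and let $j\in\mathbb Z$. Assume that for every $f\in Y\rtimes S$ supported in $\Omega$ and every $g\in K\cap G'$, the function*

$$s^j\,(M_{Y,Y'}(s)f)(g)$$

*is holomorphic at $s=0$, with value in $Y'\otimes S'$.*

*Then $m(Y,B)\le j$. Moreover, there is a non-zero subrepresentation $S_1\subset B\rtimes\sigma$, full if $S$ is full, such that the coefficient of $s^{-j}$ in $M_{Y,B}(s)$ maps $Y\rtimes S_1$ into $B\rtimes S'$.*

*Proof.* View $S$ inside $\rho\rtimes(B\rtimes\sigma)$. Let $S_1$ be the closed span of the vectors $(\lambda\otimes1)v(1)$, where $v\in S$ and $\lambda$ is a continuous functional on $\rho$. It is a non-zero subrepresentation, and it is full if $S$ is.

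Let $f\in Y\rtimes S$ be supported in $\Omega$, and let $f_s\in Y_s\rtimes S$ agree with $f$ on $K$. Apply $M_{Y,\rho}(s)$, restrict to $G'$, and apply $\lambda$. This gives

$$F_s(g)=\int (\lambda\otimes 1)\big(f_s(w\,u(x)\,g)(1)\big)\,dx,\qquad g\in G'.$$

Here $x$ runs over $d\times a$ matrices and $u(x)\in\mathrm{GL}_{d+a}$ is the corresponding unipotent element.

*Step 1. $F_s$ is entire in $s$ and lies in $Y_s\rtimes S_1$.*

The point $wu(x)g$ is the graph of the map defined by $-x$ from $g^{-1}\langle e_{d+1},\dots,e_{d+a}\rangle$ to $\Lambda$. As $x\to\infty$, it approaches the complement of $\Omega$, uniformly for $g\in K\cap G'$. So the integration is over a fixed compact set. The integrand lies in $Y\otimes S_1$.

*Step 2. The functions $F_0$ span a dense subspace of $Y\rtimes S_1$.*

Their closed span is $G'$-invariant, since $\Omega$ is. Let $\bar U\subset G$ and $\bar U'\subset G'$ be the opposite unipotent radicals of the parabolic subgroups with Levi factor containing $\mathrm{GL}_a$. Then $wu(x)\bar uw^{-1}\in\bar U$ for $\bar u\in\bar U'$.

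Take $f$ supported near the point $w\in\Omega$, with $f(\bar nw)=\psi(\bar n)\,y\otimes v$. Then $F_0$ is supported in the open cell of $G'$, and

$$F_0(\bar u)=\psi_1(\bar u)\,y\otimes(\lambda\otimes1)v(1),\qquad \psi_1(\bar u)=\int\psi(wu(x)\bar uw^{-1})\,dx .$$

Every test function $\psi_1$ supported near $1$ arises in this way. These functions $F_0$ generate $Y\rtimes S_1$ topologically.

*Step 3. Conclusion.*

By (I1) and (I2), $M_{Y,Y'}(s)$ is a restriction of $M_{Y,B}(s)M_{Y,\rho}(s)$. The assumption therefore says that $s^jM_{Y,B}(s)F_s$ is holomorphic at $0$, with value in $B\rtimes S'$.

If $m(Y,B)>j$, the leading coefficient of $M_{Y,B}$ kills every $F_0$, hence all of $Y\rtimes S_1$. This contradicts Lemma 3.1. So $m(Y,B)\le j$, and the last assertion follows from Step 2. ∎

## 4. Reduction to the Key Lemma

**Lemma 4.1 (Key Lemma).** *Let $X=u(\delta,k)\nu^\alpha\in\mathcal X$ with $\delta$ self-dual. Let $\sigma=\bigoplus\sigma_i$ be such that the $U_X\rtimes\sigma_i$ are irreducible and pairwise non-isomorphic. Put $N=X\rtimes\sigma$. Let $S,S'\subset N$ be subrepresentations, with $S$ full, and let $q:X\rtimes N\to X\rtimes(N/S')$ be the projection. If*

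$$\operatorname{Supp}(qrf)\subset\operatorname{Supp}f\qquad\text{for all } f\in X\rtimes S,$$

*then $S'=N$.*

We prove it in §5 and assume it for the rest of this section.

### 4.1. Invariants

For each $X\in\mathcal X$ with $X^*\cong X$, fix an isomorphism between the two.

**Definition.** Let $X\in\mathcal X$, let $\sigma$ be irreducible, and let $J_0$ be the leading coefficient of $J_{X,\sigma}$. We say that $X$ *commutes* with $\sigma$ if either

- $X^*\not\cong X$ and $J_0$ is bijective, or
- $X^*\cong X$ and $J_0$ is a scalar.

In the first case put $\operatorname{inv}_X(\sigma)=(m(X,\sigma),1)$. In the second put $\operatorname{inv}_X(\sigma)=(m(X,\sigma),J_0)$. This element of the group $\mathbb Z\times\mathbb C^\times$ depends only on the isomorphism class of $\sigma$.

**Lemma 4.2.** *Suppose that $X$ commutes with $\sigma$, and let $Y$ be a product of members of $\mathcal X$. Then $X$ commutes with every irreducible subquotient $\pi$ of $Y\rtimes\sigma$. Moreover, $\operatorname{inv}_X(\pi)$ is the translate of $\operatorname{inv}_X(\sigma)$ by an element depending only on $X$ and $Y$.*

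*Proof.* Both $X\times Y$ and $Y\times X^*$ are irreducible. So the leading coefficients $D$ of $M_{X,Y}$ and $D'$ of $M_{Y,X^*}$ are bijective. By (I2), the leading coefficient of $J_{X,Y\rtimes\sigma}$ is $D'(1\rtimes J_0)D$, and the orders of the poles add.

This operator is bijective. By (I1) and (1), it is also bijective on subquotients. If $X^*\cong X$, it is the scalar $J_0$ times the scalar $D'D$. ∎

### 4.2. Inducing by one block

We use the following notation. Let $X$ be a product of members of $\mathcal X$, and put $N=X\rtimes\sigma$. Let $J(s)$ be a scalar multiple of $J_{X,\sigma}(s)$ that is holomorphic and non-zero at $0$. Set

$$\Psi(s)=M(s)\circ(1\rtimes J(s))\circ R(s),$$

where $M(s)=R(s)$ if $X^*\cong X$, and $M(s)=M_{X,X^*}(s)$ otherwise.

By (I2), $\Psi(s)$ is a scalar multiple of $J_{X,N}(s)$. Hence

$$\Psi(s)(X\rtimes S)\subset X^*\rtimes S\qquad\text{for every subrepresentation } S\subset N.\tag{3}$$

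By (I2) and (I5), $M_{X,X^*}(s)$ is holomorphic at $0$ in the following two cases:

- $X$ is a block whose $\delta$ is not self-dual;
- $X=u(\delta,k)\nu^\alpha\in\mathcal X$ with $\delta$ self-dual and $\alpha\ne0$.

Indeed, the operator is then a restriction of a product of operators $M_{\delta_0,\delta_0}(s+z)$ with $z\notin\mathbb Z$. In these two cases we call $X$ *unmixed*. For unmixed $X$ the operator $M(0)$ is bijective, since $X\times X^*$ is irreducible.

**Proposition 4.3.** *Let $X$ be unmixed, and let $\sigma$ be a sum of pairwise non-isomorphic irreducible representations.*

*(i) Let $S,S'\subset N$ be subrepresentations. If $J(0)S$ is full and $\Psi(0)(X\rtimes S)\subset X^*\rtimes S'$, then $S'=N$.*

*(ii) If $\sigma$ is irreducible, then $\ker J(0)$ is the unique maximal proper subrepresentation of $N$.*

*Proof.* Since $R(0)=1$, the assumption in (i) says that $M(0)$ maps $X\rtimes J(0)S$ into $X^*\rtimes S'$. Apply Lemma 3.2 with $Y=X$, $Y'=\rho=X^*$, $c=0$ and $j=0$. It gives a full $S_1\subset\sigma$ with $X\rtimes S_1\subset S'$. Necessarily $S_1=\sigma$, which proves (i).

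Part (ii) follows from (3) and from (i) with $S'=S$. ∎

In particular, $X\rtimes\sigma$ is irreducible whenever $X$ is unmixed, $\sigma$ is irreducible and $J(0)$ is injective. This applies to every block with non-self-dual $\delta$ and every irreducible unitary $\sigma$.

**Proposition 4.4.** *Let $X=u(\delta,k)$ with $\delta$ self-dual. Let $\sigma$ be irreducible and unitary, with $U_X\rtimes\sigma$ irreducible. Then $N$ has at most two irreducible summands. They commute with $X$ and have different invariants $\operatorname{inv}_X$. If $X$ commutes with $\sigma$, then $N$ is irreducible.*

*Proof.* The operator $J(0)$ is bijective, and by (I3) its square is a scalar. Normalize it so that $J(0)^2=1$, and let $N=N^+\oplus N^-$ be the decomposition into eigenspaces.

Let $0\neq S\subset N^+$ be a subrepresentation. Put $S'=S\oplus N^-$, and let $q$ be as in the Key Lemma. We have

$$\Psi'(0)=r\,(1\rtimes J(0))+(1\rtimes J(0))\,r+1\rtimes J'(0).$$

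The operator $J(0)$ is the identity on $S$ and on $N/S'$. So (3) gives, for $f\in X\rtimes S$,

$$0=q\Psi'(0)f=2\,qrf+q(1\rtimes J'(0))f.\tag{4}$$

Thus $\operatorname{Supp}(qrf)\subset\operatorname{Supp}f$. By the Key Lemma $S'=N$, that is, $S=N^+$.

So $N^+$ is irreducible or zero. Replacing $J$ by $-J$ gives the same for $N^-$. Finally, $\Psi(0)=\pm1$ on $X\rtimes N^\pm$, which proves the assertions about commutation and invariants. ∎

**Proposition 4.5.** *Let $X=u(\delta,k)\nu^\alpha$ with $\delta$ self-dual and $0<\alpha<\frac12$. Let $\sigma$ be irreducible and unitary, with $U_X\rtimes\sigma$ irreducible. Then the unitary representation $X^*\times X\rtimes\sigma$ has at most two irreducible summands. They commute with $X$ and with $X^*$, and have different invariants $\operatorname{inv}_X$.*

*Proof.*

*Step 1. Let $T$ be an irreducible subquotient of $N$. Then $X^*\rtimes T$ is irreducible, and $X$ and $X^*$ commute with $T$.*

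The representation $X^*\rtimes T$ is a subquotient of the semisimple representation $X^*\rtimes N$. By Proposition 4.3 it has a unique maximal proper subrepresentation. Hence it is irreducible. By (1), the leading coefficient of $J_{X^*,T}$ is bijective. By (I3), so is that of $J_{X,T}$.

In view of Lemma 4.2, it remains to show that $N$ has length at most two, and that $m(X,\cdot)$ separates its composition factors.

Let $J^*(s)$ be a scalar multiple of $J_{X^*,\sigma}(-s)$ that is holomorphic and non-zero at $0$. Scale it so that

$$J^*(s)J(s)=J(s)J^*(s)=s^e,\qquad e\ge0 .$$

If $e=0$, then $N$ is irreducible and we are done. So assume $e\ge1$.

Put $H=N/\ker J(0)$, which is irreducible by Proposition 4.3. Let $\Psi_H(s)$ be the operator induced by $\Psi(s)$ on $X\rtimes H$. Proposition 4.3(i), with $S=N$ and $S'=\ker J(0)$, shows that $\Psi_H(0)\ne0$. By Step 1, $\Psi_H(0)$ is bijective.

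*Step 2. $e=1$.*

Let $q$ be the projection induced by $N\to H$. Then $q\circ s^e\Psi(s)^{-1}=s^e\Psi_H(s)^{-1}\circ q=O(s^e)$. On the other hand,

$$s^e\Psi(s)^{-1}M(s)=R(s)^{-1}(1\rtimes J^*(s))=(1-sr+O(s^2))\,(1\rtimes J^*(s)).$$

Suppose that $e\ge2$. Applying $q$ and taking the coefficient of $s$ gives

$$q\,r\,(1\rtimes J^*(0))=q\,(1\rtimes (J^*)'(0)).\tag{5}$$

Let $S=\operatorname{Im}J^*(0)\neq0$ and $f\in X\rtimes S$. By exactness, $f$ has a preimage under $1\rtimes J^*(0)$. Multiplying by a cutoff function, we may choose the preimage to be supported in any given neighborhood of $\operatorname{Supp}f$.

So (5) implies $\operatorname{Supp}(qrf)\subset\operatorname{Supp}f$. The Key Lemma now gives $\ker J(0)=N$, a contradiction.

*Step 3. Conclusion.*

We have $\operatorname{Im}J^*(0)\subset\ker J(0)$. Conversely, if $J(0)v=0$, then differentiating $J^*(s)J(s)v=sv$ gives $v=J^*(0)J'(0)v$. Hence $\ker J(0)=\operatorname{Im}J^*(0)$. This representation is irreducible, by Proposition 4.3(ii) applied to $X^*$.

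So $N$ has the two composition factors $H$ and $\ker J(0)$. The operator $\Psi(0)$ vanishes on $X\rtimes\ker J(0)$, whereas $\Psi_H(0)\neq0$. Thus $m(X,\ker J(0))<m(X,H)$. ∎

### 4.3. Proof of Theorem A

Call a finite set $\mathcal C\subset\mathcal X$ *closed* if its members have self-dual $\delta$, and if with each $X$ it contains $X^*$ and all the factors of $U_X$.

Passing from $X$ to $U_X$ lowers the height. So every finite set of members of $\mathcal X$ with self-dual $\delta$ is contained in a closed set. The members of a closed set $\mathcal C$ group into blocks $Z_1,\dots,Z_\ell$, which we list in order of non-decreasing height. Put $Z_{\mathcal C}=Z_\ell\times\dots\times Z_1$.

**Lemma 4.6.** *Let $\mathcal C$ be closed. Let $\sigma$ be irreducible and unitary, and suppose that every member of $\mathcal C$ commutes with $\sigma$. Then $Y\rtimes\sigma$ is irreducible for every product $Y$ of members of $\mathcal C$.*

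*Proof.* We use induction on the maximal height in $\mathcal C$, and attach the factors of $Y$ one at a time. By Lemma 4.2, all members of $\mathcal C$ commute with the representation obtained at each stage.

Attach first the factors $X$ with $\alpha=0$. The representation $\sigma'$ obtained so far is unitary. Also $U_X\rtimes\sigma'$ is irreducible, by the induction hypothesis, or trivially in height one. So $X\rtimes\sigma'$ is irreducible by Proposition 4.4.

The remaining factors preserve irreducibility by Proposition 4.3(ii). ∎

**Proposition 4.7.** *Let $\mathcal C$ be closed, and let $\sigma$ be irreducible and unitary. Then $Z_{\mathcal C}\rtimes\sigma$ is a direct sum of at most $2^\ell$ irreducible representations. Each commutes with all members of $\mathcal C$, and different summands have different vectors $(\operatorname{inv}_X)_{X\in\mathcal C}$.*

*Proof.* We use induction on $\ell$. Let $\mathcal C'$ be the closed set corresponding to $Z_1,\dots,Z_{\ell-1}$, and let $\sigma'$ be a summand of $Z_{\mathcal C'}\rtimes\sigma$. Let $X$ be the factor of $Z_\ell$ with $\alpha\geq0$.

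The factors of $U_X$ lie in $\mathcal C'$, so $U_X\rtimes\sigma'$ is irreducible by Lemma 4.6. By Proposition 4.4 or 4.5, $Z_\ell\rtimes\sigma'$ has at most two summands. They commute with the factors of $Z_\ell$ and are separated by $\operatorname{inv}_X$.

By Lemma 4.2 they also commute with the members of $\mathcal C'$. By the same lemma, summands coming from different $\sigma'$ are separated by the invariants attached to $\mathcal C'$. ∎

*Proof of Theorem A.* Write $\tau=\tau''\times\tau'$, where $\tau'$ is the product of the blocks of $\tau$ with self-dual $\delta$, and $\tau''$ is the product of the others. Choose a closed set $\mathcal C$ containing the factors of $\tau'$. Decompose $Z_{\mathcal C}\rtimes\sigma=\bigoplus_i\sigma_i$ as in Proposition 4.7.

Each $\tau'\rtimes\sigma_i$ is irreducible by Lemma 4.6, and it is unitary. Attaching the blocks of $\tau''$ one at a time preserves irreducibility, by Proposition 4.3. So each $\tau\rtimes\sigma_i$ is irreducible. By Lemma 4.2 these representations have different invariants, so they are pairwise non-isomorphic.

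Hence

$$Z_{\mathcal C}\rtimes(\tau\rtimes\sigma)\cong\bigoplus_i\tau\rtimes\sigma_i$$

is multiplicity free. A repeated constituent of $\tau\rtimes\sigma$ would produce a repeated constituent here. So $\tau\rtimes\sigma$ is multiplicity free, of length at most $2^\ell$. ∎

### 4.4. Proof of Theorem B

It is enough to treat $\tau=X=u(\delta,k)$. Put $\sigma=\sigma_1\oplus\sigma_2$ and $N_i=X\rtimes\sigma_i$, so that $N=N_1\oplus N_2$. Suppose that $N_1$ and $N_2$ have a common constituent $\pi$. Let $S\subset N$ be the diagonal copy of $\pi$. It is full, and it is a proper subrepresentation.

*Case 1: $\delta$ is not self-dual.*

Here $N_1\cong\pi\cong N_2$. By (I2), $m(X,\pi)=m(X,\sigma_i)+m(X,X)$ for both $i$. So $m(X,\sigma_1)=m(X,\sigma_2)$, and $J(0)$ is bijective on all of $N$. Hence $J(0)S$ is full. Now (3) and Proposition 4.3(i) give $S=N$, a contradiction.

*Case 2: $\delta$ is self-dual.*

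We use induction on $k$. Let $\mathcal C$ be the smallest closed set containing the factors of $U_X$. Its members are unitary and have height less than $k$.

A summand of $Z_{\mathcal C}\rtimes\pi$ occurs in both $X\rtimes\sigma_1'$ and $X\rtimes\sigma_2'$, for some summands $\sigma_i'$ of $Z_{\mathcal C}\rtimes\sigma_i$. The representations $U_X\rtimes\sigma_i'$ are irreducible by Proposition 4.7 and Lemma 4.6. They are non-isomorphic by the induction hypothesis. Replacing $\sigma_i$ by $\sigma_i'$, we may assume that $\sigma$ satisfies the hypothesis of the Key Lemma.

By Proposition 4.4, $\pi$ is an eigenspace of the leading coefficient of each $J_{X,\sigma_i}$. Compute $\operatorname{inv}_X(\pi)$ from $\sigma_1$ and from $\sigma_2$. This shows that $m(X,\sigma_1)=m(X,\sigma_2)$ and that the two eigenvalues agree.

We may therefore normalize $J(s)$ so that $J(0)^2=1$ and both copies of $\pi$ lie in $N^+$. Then $S'=S\oplus N^-$ is a proper subrepresentation of $N$. Equation (4) holds as before, and contradicts the Key Lemma. ∎

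## 5. Proof of the Key Lemma

### 5.1. A statement on general linear groups

Fix a self-dual $\delta$ and $k\ge2$. Put

$$u_j=u(\delta,j),\qquad m_j=m(u_j,u_j),\qquad A=u_{k-1}\nu^{-1/2},\qquad B=u_{k-1}\nu^{1/2}.$$

We have $m_0=0$, and $m_1=1$ by (I5).

**Proposition 5.1.**

*(i) The leading coefficient $D$ of $M_{A,B}$ is not injective, and its image is $U(\delta,k-1)$.*

*(ii) $m(A,B)\ge m_k-1$.*

*Proof.*

*Step 1. $D$ kills every proper subrepresentation $T\subset A\times B$.*

Since $A\times A$ is irreducible, (I2) shows that the leading coefficient of $M_{A,A\times B}$ is a multiple of $1\times D$. By naturality, $A\times D(T)\subset T\times A$ inside $A\times B\times A$.

So the projection $A\times B\to(A\times B)/T$ vanishes on $A\times D(T)$. By Lemma 3.1, $D(T)=0$.

*Step 2. Proof of (i).*

By (2), $u_k\subset\delta\nu^{-h}\times B$. By the dual form of (2), there is a surjection $u_{k-2}\times\delta\nu^{-h}\to A$. By Lemma 3.1 it induces a non-zero map

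$$u_{k-2}\times u_k\to A\times B.$$

The source is irreducible, so this is an embedding. Now (i) follows from Theorem 2.2 and Step 1.

*Step 3. $m(B,A)\le m_{k-2}$.*

By (2), $B\subset u_{k-2}\times\delta\nu^{h}$ and $A\subset\delta\nu^{-h}\times u_{k-2}$. By (I2), $M_{B,A}(s)$ is a restriction of the product of $M_{u_{k-2},u_{k-2}}(s)$ with the operators attached to the pairs

$$(\delta\nu^h,\delta\nu^{-h}),\qquad(\delta\nu^h,u_{k-2}),\qquad(u_{k-2},\delta\nu^{-h}).$$

Each of these three is a restriction of a product of operators $M_{\delta,\delta}(s+x)$ with $x>0$. So they are holomorphic at $0$.

*Step 4. Proof of (ii).*

Let $o(X,Y)$ be the order of the pole of $\mu_{X,Y}$ at $0$, with zeros counted negatively. Put $\varphi(j)=o(\delta\nu^j,\delta)$. Since $\mu_{\delta,\delta}$ is even, so is $\varphi$. The leading coefficient of $M_{u_j,u_j}$ is a scalar, so $o(u_j,u_j)=2m_j$. In particular $\varphi(0)=2$.

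Write $x_+=\max(x,0)$. By (I2),

$$2m_n=\sum_{j\in\mathbb Z}(n-|j|)_+\,\varphi(j),\qquad o(A,B)=\sum_{j\in\mathbb Z}(k-1-|j+1|)_+\,\varphi(j).$$

Symmetrize the second sum under $j\mapsto-j$. For $j\ne0$ the coefficient of $\varphi(j)$ becomes $\frac12\big((k-|j|)_++(k-2-|j|)_+\big)$. For $j=0$ it is $k-2$. Therefore

$$o(A,B)=m_k+m_{k-2}-\varphi(0)=m_k+m_{k-2}-2 .$$

By (I3), the composition of $D$ with the leading coefficient of $M_{B,A}$ is a scalar. This scalar is zero, because $D$ is not injective. Hence

$$m(A,B)+m(B,A)\ge o(A,B)+1 .$$

Together with Step 3, this gives (ii). ∎

### 5.2. Proof of Lemma 4.1

Put $j=m(X,X)-1$, and let $B=u(\delta,k-1)\nu^{\alpha+1/2}$.

*Step 1. First descent.*

Apply Lemma 3.2 with $Y=Y'=X$ and the first embedding in (2). To check its assumption, let $f\in X\rtimes S$ be supported in $\Omega$, and let $g\in K\cap G'$. The subspace corresponding to $g$ contains $\Lambda$, so it lies outside $\operatorname{Supp}f$. Therefore

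$$c\,s^{j}(M_{X,X}(s)f)(g)=s^{-1}f(g)+(rf)(g)+O(s)=(rf)(g)+O(s).$$

By the hypothesis of the Key Lemma, $(rf)(g)\in X\otimes S'$.

We conclude that $m(X,B)\le j$. We also obtain a full $S_1\subset B\rtimes\sigma$ such that the coefficient $C$ of $s^{-j}$ in $M_{X,B}(s)$ satisfies

$$C(X\rtimes S_1)\subset B\rtimes S'.\tag{6}$$

If $k=1$, then $j=0$, $B$ is trivial and $C$ is the identity. The $\sigma_i$ are irreducible and pairwise non-isomorphic, so $S_1=\sigma$. Then (6) gives $S'=N$.

From now on assume that $k\ge2$ and $S'\ne N$. Put $A=u(\delta,k-1)\nu^{\alpha-1/2}$.

*Step 2. Second descent.*

By (I4) and (6), the operator $s^jM_{B^\vee,X^\vee}(s)$ is holomorphic at $0$, and its value there maps $B^\vee\rtimes S'^\perp$ into $X^\vee\rtimes S_1^\perp$. Here $S'^\perp\ne0$.

By (2), $X^\vee$ embeds into $\rho\times A^\vee$, where $\rho$ is a twist of $\delta^\vee$. Apply Lemma 3.2 with $Y=B^\vee$ and $Y'=X^\vee$, and transpose back using (I4).

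We obtain $m(A,B)\le j$. We also obtain a non-zero subrepresentation $S_2\subset A^\vee\rtimes\sigma^\vee$ such that the coefficient of $s^{-j}$ in $M_{A,B}(s)$ maps $A\rtimes S_1$ into $B\rtimes S_2^\perp$.

By Proposition 5.1(ii), $m(A,B)=j$. So this coefficient is the leading coefficient $D$, and

$$D(A\rtimes S_1)\subset B\rtimes S_2^\perp.\tag{7}$$

*Step 3. Contradiction.*

By Proposition 5.1(i), $D=\iota\circ p$, where $p:A\times B\to U_X$ is surjective and $\iota:U_X\to B\times A$ is injective.

Since $S_1$ is full, Lemma 3.1 shows that $p(A\rtimes S_1)$ projects non-trivially to each $U_X\rtimes\sigma_i$. These representations are irreducible and pairwise non-isomorphic. Hence $p(A\rtimes S_1)=U_X\rtimes\sigma$.

Now (7) says that $\iota(U_X\rtimes\sigma)\subset B\rtimes S_2^\perp$. Equivalently, the non-zero morphism $\iota^\vee:B^\vee\times A^\vee\to U_X^\vee$ vanishes on $B^\vee\rtimes S_2$. This contradicts Lemma 3.1. ∎
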